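\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\C}{{\bf C}}
\newcommand{\Hs}{{\mathcal H}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Em}{\operatorname{Em}}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\Aut}{\operatorname{Aut}}

\title{The components of the locus of curves with prescribed group action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite group acting on curves of genus $g\ge2$ with given ramification type. We classify the components of the corresponding Hurwitz space, for all $G$ and all types, in terms of a lifting invariant and a part of the generating system whose length is polylogarithmic in $|G|$. In particular, the Conway--Parker theorem holds with no assumption on the multiplicities of the conjugacy classes. It follows that every ramification type has at most $\exp(O(\log^6|G|))$ components, and that topological equivalence of finite group actions in genus $g$ can be decided in time quasi-polynomial in $g$.
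\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group and $\C=(C_1,\dots,C_r)$ an unordered tuple of non-trivial conjugacy classes of $G$. The $G$-curves of genus $g$ with ramification type $\C$ are parameterized by a Hurwitz space $\Hs(g,G,\C)$. Its image in the moduli space $\M_g$ is denoted by $\M(g,G,\C)$. Magaard, Shaska, Shpectorov and V\"olklein \cite{MSSV} studied these loci and the inclusions between them, and determined when $G$ is the full automorphism group. They counted the components by computer for the large automorphism groups in genus at most $10$, and left the general problem of the components open.

The general theorems on this problem fix $G$, and then require either the genus $g_0$ of the quotient curve or the multiplicities of conjugacy classes in $\C$ to be sufficiently large. This is a serious restriction in the study of $\M_g$. For example, $|G|$ and $r$ can both be of the order of $\sqrt g$, with $g_0=0$ and no class repeated. Those theorems then do not apply, and the direct method has to deal with up to $|G|^r$ generating systems. Part I recalls what is known.

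In Part II we prove a classification theorem that is uniform in $G$ and makes no assumption on multiplicities (Theorem \ref{main}). Part III draws three conclusions from it. Put $\ell=\lceil\log_2|G|\rceil$.

\begin{enumerate}
\item[(A)] Suppose that for each proper normal subgroup of $G$, at least $5100\,\ell^4$ of the $C_i$ lie outside it. Then the lifting invariant classifies the components of $\Hs(g,G,\C)$, for every $g_0$. Their number is $0$ or the order of an explicit quotient of the Schur multiplier (Theorem \ref{thmA}). The classes $C_i$ may all be different. For simple $G$ the only hypothesis is $r\ge5100\,\ell^4$.

\item[(B)] For {\bf every} type $(g,G,\C)$ there is a normal subgroup $N$, containing all but $O(\ell^5)$ of the $C_i$, such that the branch points with inertia in $N$ contribute nothing but a lifting invariant. All but $O(\ell^2)$ handles of the quotient curve can be discarded. This gives an exact description of the set of components (Theorem \ref{thmB}).

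\item[(C)] Every locus $\M(g,G,\C)$ has at most $2^{O(\ell^6)}$ components, whatever $g$ and $\C$ are. The components of $\Hs(g,G,\C)$ can be counted, and topological equivalence of two actions can be decided, in time $\exp(O(\log^6g))$ (Theorem \ref{thmC}).
\end{enumerate}

We do not claim that the exponents are optimal. However, the threshold in (A) has to be at least linear in $\ell$, the space $\Hs(g,G,\C)$ can have $2^{\ell(\ell-1)/2}$ components, and a polynomial time algorithm in (C) would solve the group isomorphism problem in polynomial time (Remark \ref{sharp}). Our results say nothing new about loci of very small dimension, such as those of the large automorphism groups. They reduce all other cases to computations of polylogarithmic length. The classification of finite simple groups is not used.

\medskip\noindent
{\bf Notation:} Curves are compact Riemann surfaces. Throughout, $G\ne1$ and $\ell=\lceil\log_2|G|\rceil$, so a chain of subgroups of $G$ has at most $\ell$ strict inclusions. We write $x^a=a^{-1}xa$ and $[a,b]=a^{-1}b^{-1}ab$. The lower central series of a finite group $N$ is $N=\gamma_1\supset\gamma_2\supset\cdots$, and its last term is $\gamma_\infty$. All implied constants are absolute.

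\part{Survey of known results}

\subsection{Components and generating systems}\label{orbits}
A generating system of type $(g,G,\C)$ is a tuple
$$(a_1,b_1,\dots,a_{g_0},b_{g_0},x_1,\dots,x_r)$$
of generators of $G$ with $\prod[a_j,b_j]\prod x_i=1$, where the $x_i$ lie in the classes $C_i$ in some order. The orbit genus $g_0$ is given by the Riemann--Hurwitz formula. The components of $\Hs(g,G,\C)$ correspond to the orbits of the mapping class group on these systems, see \cite{FV}, \cite{BR}, \cite{CLP}. They have dimension $3g_0-3+r$.

If this dimension exceeds $3$, then $G$ is the full automorphism group of the general curve in each component \cite[Theorem 5.1]{MSSV}. The components of $\M(g,G,\C)$ are then the components of $\Hs(g,G,\C)$ modulo the stabilizer of $\C$ in $\Aut(G)$.

\subsection{Many branch points in each class}
The theorem of Conway and Parker, published by Fried and V\"olklein \cite{FV}, treats $g_0=0$. In its general form it says that the lifting invariant separates the orbits once every class that occurs in $\C$ occurs often enough. See Ellenberg, Venkatesh and Westerland \cite{EVW}, Wood \cite{Wo}, and Bogomolov and Kulikov \cite{BK}. L\"onne \cite{Lo} treats branch stabilization by means of crossed modules and monoids of fractions, also over other surfaces. The formal part of our section \ref{invariant} is of the same kind. Seguin \cite{Se} counts components asymptotically for fixed $G$. Landesman and Levy \cite{LL} prove stability for the homology of Hurwitz spaces and Hurwitz modules, and describe its stable value, again for a fixed group or rack.

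The standard proof of the Conway--Parker theorem uses the pigeonhole principle to find an entry that is repeated more often than its order. It then uses the fact that a sequence of surjections of finite sets eventually consists of bijections. The first step needs repeated classes, and the second gives no bound. Sections \ref{conj} and \ref{cancel} replace these two steps.

\subsection{Large orbit genus}
For free actions with $g_0$ large, the orbits correspond to the elements of $H_2(G)$, by Livingston \cite{Li} and Dunfield and Thurston \cite{DT}. Catanese, L\"onne and Perroni \cite{CLP} extended this to ramified actions; see also Samperton \cite{Sa}. For abelian groups the classification is known for all $g_0$ \cite{Ed}.

\subsection{Computations}
Braid orbits can be enumerated with the package of Magaard, Shpectorov and V\"olklein \cite{MSV}. Conti, Ghigi and Pignatelli \cite{CGP} listed the topological types with $g_0=0$ and $g\le39$, apart from three cases. Disney-Hogg and Zuev \cite{DZ} approach the equivalence problem by machine learning. We know of no earlier algorithm for this problem with a quasi-polynomial bound on its running time.

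\subsection{Sources of the method}
The greedy construction of sets of subproducts is a variant of the cube doubling of Babai and Szemer\'edi \cite{BS}. The estimate in Lemma \ref{coset} is modelled on Gleason's use of convolutions to show that commutators of small elements are much smaller, see \cite{Gl}, \cite{BGT}. The symmetry sets in Lemma \ref{trivialhandle} come from additive combinatorics \cite{TV}.

\part{Equivalence of generating systems}

\section{Words}

A {\bf letter} is either a {\bf point} $x$, with value $x\in G\setminus\{1\}$, or a {\bf handle} $(a,b)\in G^2$. A {\bf word} is a finite sequence of letters. Its product $\pi(t)$ is defined multiplicatively by $\pi(x)=x$ and $\pi(a,b)=[a,b]$. Its entries generate a subgroup $\langle t\rangle$, and $t$ is called {\bf generating} if $\langle t\rangle=G$. The word $t^a$ is obtained by conjugating all entries by $a$. The {\bf type} of a word is its number of handles together with the multiset of the $G$-classes of its points.

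Let $\Sigma_t$ be the boundary connected sum of a punctured disc for each point and a one-holed torus for each handle, in the given order. Then $t$ is a homomorphism $\pi_1(\Sigma_t)\to G$, with base point on the boundary. We write $t\sim t'$ if these homomorphisms correspond under a homeomorphism $\Sigma_t\to\Sigma_{t'}$ that is the identity on the boundary. The homeomorphism matches the punctures, so we can follow an individual point through an equivalence.

Equivalence is compatible with concatenation and conjugation. It preserves $\pi(t)$, $\langle t\rangle$ and the type. By \ref{orbits}, the components of $\Hs(g,G,\C)$ are the classes of generating words of product $1$ and of the appropriate type.

We use three standard consequences of the Birman exact sequence and of the usual generators of mapping class groups and surface braid groups \cite{FM}.
\begin{enumerate}
\item[(F1)] Equivalence is generated by {\bf local moves}, which replace one letter or two adjacent letters by an equivalent word. For words without handles it is generated by the braid moves $x\,y\sim y\,y^{-1}xy$, in which the second letter on the right has value $x^y$.
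\item[(F2)] An equivalence $xA\sim x'A'$ that matches the first points is the composite of a push of the first point along a loop and an equivalence of the remaining word. A push is a sequence of local moves, each involving the pushed point.
\item[(F3)] Let $A$ consist of points. The equivalences of $AE$ that preserve the set of points of $A$ are generated by the equivalences of $A$ and those of $yE$ that keep $y$ in front, where $y$ is the last point of $A$.
\end{enumerate}

A change of basis of $\pi_1(\Sigma_t)$ that preserves the boundary word and the conjugacy classes of the punctures is induced by a homeomorphism \cite{ZVC}. This gives, by direct computation,
\begin{gather}
VW\ \sim\ W\,V^{\pi(W)}\ \sim\ W^{\pi(V)^{-1}}\,V, \label{swap}\\
y\,(a,b)\ \sim\ (ay^{-1},b)\,y^b\ \sim\ (ay^{-1},yb)\,y^{ab}, \label{push}\\
(a,b)(a',b')\ \sim\ (f^{-1}a,\,b^f)\,(a'b^{-1},\,bb'),\qquad f=b'a'b^{-1}. \label{slide}
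\end{gather}
In \eqref{swap} we say that the word which gets conjugated passes {\bf under} the other, and that the other passes {\bf over} it. Thus a letter can be moved to any position, either keeping its own value (over) or leaving all other letters unchanged (under). A word of product $1$ commutes with every word.

Put $\gen(L)=\{z\}$ for a point $L=z$, and $\gen(L)=\{b,ab\}$ for a handle $L=(a,b)$. This set generates $\langle L\rangle$. By \eqref{swap} and \eqref{push}, for every point $y$ and every $z\in\gen(L)$ we have
\begin{equation}\label{pass}
y\,L\ \sim\ L'\,y^z,
\end{equation}
where the entries of $L'$ are those of $L$, possibly multiplied by $y^{\pm1}$.

Let $Q$ be a set of letters of $t$, and let $t\setminus Q$ be the word obtained by deleting them. Moving the letters of $Q$ to the right end, under the others, gives
$$t\ \sim\ (t\setminus Q)\,\tilde Q.$$
Here each letter of $Q$ has been conjugated by the product of the letters of $t\setminus Q$ to its right.

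\begin{Lemma}\label{subword}
(a) If $Q_1\subset Q$, then $t\setminus Q_1\sim(t\setminus Q)V$ and $\tilde Q\sim V\tilde Q_1$ for some word $V$.

(b) A local move on letters outside $Q$ changes neither $\tilde Q$ nor the class of $t\setminus Q$.
\end{Lemma}

\begin{proof}
Let $V$ be the subword of $\tilde Q$ that comes from $Q\setminus Q_1$. The first equivalence in (a) is clear. Now move the other letters of $\tilde Q$ to the right, under those of $V$. For $q\in Q_1$, the part of $t\setminus Q_1$ to the right of $q$ has the same product as the corresponding part of $t\setminus Q$ followed by the corresponding part of $V$. Hence the result is $V\tilde Q_1$. Part (b) holds because local moves preserve products.
\end{proof}

\section{Splitting off generators}

In sections 3 to 6 we fix a normal subgroup $N\ne1$ of $G$. A point is {\bf heavy} if its value lies in $N$, and {\bf light} otherwise. A heavy word is a word consisting of heavy points. A {\bf basis word} is a heavy word of length at most $\ell$ that generates $N$.

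A word is {\bf $k$-rich} if it has $k$ disjoint sets of heavy points, each of which becomes a basis word when its members are replaced by suitable $G$-conjugates. This depends only on the type. Deleting $j$ points from a $k$-rich word leaves a $(k-j)$-rich word. We will also apply all definitions and results to heavy words with the pair $(N,N)$ in place of $(G,N)$, keeping the same $\ell$. A word that is $k$-rich for $(N,N)$ is $k$-rich for $(G,N)$.

A word $t$ {\bf emits} the heavy word $W$ if $t\sim Wt'$ with $t'$ generating. We call $t'$ the remainder. Let $\Em(t)\subset N$ be the set of values of the single points that $t$ emits. It contains every letter of every word emitted by $t$. A {\bf subproduct} of $W=z_1\cdots z_n$ is an element $z_{i_1}\cdots z_{i_j}$ of $N$ with $j\ge0$ and $i_1<\dots<i_j$.

\begin{Lemma}\label{mono}
If $t$ emits $W$ with remainder $t'$, then $y\,\Em(t')\,y^{-1}\subset\Em(t)$ for every subproduct $y$ of $W$.
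\end{Lemma}

\begin{proof}
Let $t'\sim xt''$ with $t''$ generating. In $Wxt''$ move $x$ to the front, under the letters that occur in $y$ and over the others. This does not change $t''$.
\end{proof}

\begin{Lemma}\label{regen}
If $t$ is generating and $4\ell^2$-rich, then $\Em(t)$ generates $N$. Hence a generating $(4\ell^2+j\ell)$-rich word emits a concatenation of $j$ basis words.
\end{Lemma}

\begin{proof}
Put $R(t)=\langle\Em(t)\rangle$. By Lemma \ref{mono}, $R(t')\subset R(t)$ for every remainder $t'$. If this inclusion is strict after the emission of some word of length at most $2\ell$, replace $t$ by $t'$. This happens at most $\ell$ times. So we may assume that $t$ is $(\ell+1)$-rich and that $R(t')=R(t)=:R$ whenever at most $2\ell$ points have been emitted. Emitting one point at a time, we get $t\sim SS't'$, where $t'$ is generating and $\langle S\rangle=\langle S'\rangle=R$.

Let $y$ be a letter of $S'$, let $L$ be a letter of $t'$, and let $z\in\gen(L)$. Moving $y$ and $L$ over other letters, write $S'\sim S''y$ and $t'\sim LB$. With $V=SS''L'$, formula \eqref{pass} gives
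$$t\ \sim\ V\,y^z\,B\ \sim\ y^z\,V^{y^z}B.$$
The group $\langle V\rangle$ contains $R$. So it contains $y$, hence $\langle L\rangle$, hence $y^z$. Thus $\langle V^{y^z}\rangle=\langle V\rangle$, and $V^{y^z}B$ is generating. It follows that $y^z\in R$.

The elements $y$ generate $R$ and the elements $z$ generate $G$, so $R$ is normal in $G$. Some set of at most $\ell$ letters of $t$ generates $G$. Every other heavy point can be moved to the front under the rest, so its class lies in $R$. Since $t$ is $(\ell+1)$-rich, $R=N$.

To emit a basis word, repeatedly emit a point that lies outside the subgroup generated by the previous ones.
\end{proof}

\section{Conjugating a branch point}\label{conj}

We show that a heavy point can be given any value in its class. One argument handles $\gamma_\infty=\gamma_\infty(N)$, and another handles the nilpotent group $N/\gamma_\infty$.

\begin{Lemma}\label{coset}
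A generating $296\ell^3$-rich word $t$ emits a word whose set of subproducts contains a coset of $\gamma_\infty$.
\end{Lemma}

\begin{proof}
Put $m=2\ell+1$ and $\eps=1/(32m)$. We work in the group algebra $\bR[N]$, with $\|\cdot\|$ the sum of the absolute values of the coefficients.

\smallskip\noindent{\bf Step 1: Construction of the word.}
Start with $K=\{1\}$. As long as the current remainder emits some $z$ with $|Kz\setminus K|>\eps|K|$, emit it and replace $K$ by $K\cup Kz$. Since $1+\eps\ge2^\eps$, this stops after at most $\ell/\eps$ steps. We get $t\sim W_1t_1$, and the final set $K_1$ is the set of subproducts of $W_1$. Start afresh with $t_1$, and so on, $m$ times in all. Thus $t_{i-1}\sim W_it_i$, and at most $32m^2\ell\le288\ell^3$ points are emitted. We claim that $W_1\cdots W_m$ has the required property.

Let $\mu_i$ be the uniform probability measure on $K_i$. Put $\mu=\mu_1\cdots\mu_m$ and $X=\Em(t_m)\cup\{1\}$. For $x\in X$ and $y\in K_{i+1}\cdots K_m$ we have $yxy^{-1}\in\Em(t_i)\cup\{1\}$ by Lemma \ref{mono}. So the stopping rule gives $\|\mu_iy(x-1)\|\le2\eps$. Let $|v|$ denote word length with respect to $X\cup X^{-1}$. The triangle inequality yields
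\begin{equation}\label{small}
\|\mu_i\,y\,(v-1)\|\ \le\ 2\eps|v|\qquad(y\in K_{i+1}\cdots K_m).
\end{equation}

\smallskip\noindent{\bf Step 2: Products of differences.}
Let $a_j,b_j\in N$ satisfy $\sum_{j=1}^m\max(|a_j|,|b_j|)\le2m$. We claim that
\begin{equation}\label{product}
\|\mu\,(a_1-b_1)\cdots(a_m-b_m)\|\ \le\ 4^{-m}.
\end{equation}
Put $\nu_0=1$ and $\nu_j=\mu_{m-j+1}\,\nu_{j-1}\,(a_j-b_j)$. Then $\nu_m$ is the element in \eqref{product}. The support of $\nu_{j-1}$ consists of elements $yv$ with $y\in K_{m-j+2}\cdots K_m$ and $v\in\{a_1,b_1\}\cdots\{a_{j-1},b_{j-1}\}$. For each of them, \eqref{small} gives
$$\|\mu_{m-j+1}\,yv\,(a_j-b_j)\|\ \le\ 2\eps\,(|va_j|+|vb_j|)\ \le\ 8\eps m\ =\ 1/4.$$
Thus $\|\nu_j\|\le\|\nu_{j-1}\|/4$, which proves \eqref{product}.

\smallskip\noindent{\bf Step 3: Iterated conjugates.}
To a sequence $(s_0,\dots,s_{m-1})$ in $N$ attach the elements
$$w_0=s_0,\qquad v_0=1,\qquad w_j=w_{j-1}s_jw_{j-1}^{-1},\qquad v_j=v_{j-1}s_jv_{j-1}^{-1}.$$
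Call the sequence admissible if all $s_j$, $w_j$, $v_j$ lie in $X$. The differences $d_j=w_j-v_j$ satisfy
$$d_j\ =\ d_{j-1}(s_j-1)\,v_{j-1}^{-1}\ -\ (w_j-1)\,d_{j-1}\,v_{j-1}^{-1}.$$
Absorb $v_{j-1}^{-1}$ into the factor preceding it. By induction, for an admissible sequence $d_j$ is a signed sum of $2^j$ products of $j+1$ differences, and in each product the lengths add up to at most $2j+1$. So \eqref{product} gives $\|\mu d_{m-1}\|\le2^{-m}$. Hence $w_{m-1}v_{m-1}^{-1}$ lies in the subgroup
$$M\ =\ \langle\, a\in N:\ \|\mu a-\mu\|\le2^{-m}\,\rangle.$$

\smallskip\noindent{\bf Step 4: $M$ contains $\gamma_\infty$.}
The word $t_m$ is $8\ell^2$-rich. By Lemma \ref{regen} it emits a concatenation $S'_1\cdots S'_\ell\,S_0\cdots S_{m-1}$ of basis words. Choose a letter $s_j$ of each $S_j$.

Then $w_j$ is a letter of a word equivalent to $S_0\cdots S_j$. Indeed, move $w_{j-1}$ and $s_j$ next to each other over the other letters, and pass $s_j$ to the left under $w_{j-1}$. The same holds for $v_j$ when $j\ge1$. By Lemma \ref{mono}, the sequence $(ys_jy^{-1})_j$ is admissible for every subproduct $y$ of $S'_1\cdots S'_\ell$. So $M$ contains all elements $yay^{-1}$, where $a=w_{m-1}v_{m-1}^{-1}$.

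These elements generate the normal closure of $a$ in $N$. To see this, start with $\langle a\rangle$, and for $i=\ell,\dots,1$ adjoin the conjugates of the current subgroup by the letters of $S'_i$. At each step the subgroup grows unless it is already normal.

Let $N_j$ be the normal closure in $N$ of the elements $w_jv_j^{-1}$, for all choices of the letters. We have shown that $N_{m-1}\subset M$. Clearly $N_0=N$. Modulo $N_j$, the element $v_{j-1}^{-1}w_{j-1}$ commutes with every letter of $S_j$, so it is central. Thus $N_j\supset[N_{j-1},N]$, and $M\supset\gamma_m\supset\gamma_\infty$.

\smallskip\noindent{\bf Step 5: Conclusion.}
Every element of $M$ is a product of fewer than $2^\ell$ of its defining generators. So $\|\mu a-\mu\|\le2^{\ell-m}$ for $a\in\gamma_\infty$. Choose $k$ at random according to $\mu$. For given $a\in\gamma_\infty$, the probability that $ka$ lies outside the support of $\mu$ is at most $2^{\ell-m}$. Since $|\gamma_\infty|\,2^{\ell-m}\le1/2$, the support contains some coset $k\gamma_\infty$. This support is the set of subproducts of $W_1\cdots W_m$.
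\end{proof}

Call a heavy word {\bf $k$-spanning} if it has $k$ disjoint sets of points, each generating $N$ modulo $\gamma_2$. This property is preserved when the points are permuted and replaced by $N$-conjugates.

\begin{Lemma}\label{nilp}
Let $F$ be $k$-spanning, $k\ge1$, let $w$ be a heavy point, and let $a\in N$. Then $wF\sim w^{a'}F'$ for some $a'\in a\gamma_{k+1}$, by an equivalence that matches the first points.
\end{Lemma}

\begin{proof}
Note that $F'$ is again $k$-spanning. For a letter $z$ of $F$, bring $z$ next to $w$ and apply two braid moves. This replaces $w$ by $w^z$ and leaves the other points unchanged modulo $\gamma_2$. The case $k=1$ follows.

Assume the claim for $k$, and let $F$ be $(k+1)$-spanning. Write $F\sim F_1S$, where $F_1$ is $k$-spanning and $S=s_1\cdots s_n$ generates $N$ modulo $\gamma_2$. By induction $wF\sim w^bF_2S$ with $b\,\pi(S)\in a\gamma_{k+1}$.

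Now let $s_1,\dots,s_n$ in turn pass over the $k$-spanning word, and each time apply the induction hypothesis to the point that has just passed. This gives $F_2S\sim S^*F_3$, where $S^*=s_1^{b_1}\cdots s_n^{b_n}$ and the $b_i\in\gamma_k$ can be prescribed modulo $\gamma_{k+1}$. We have
$$\pi(S^*)\ \equiv\ \pi(S)\prod_i[s_i,b_i]\pmod{\gamma_{k+2}}.$$
The commutator map $N/\gamma_2\times\gamma_k/\gamma_{k+1}\to\gamma_{k+1}/\gamma_{k+2}$ is bilinear, and its image generates the target. So we can arrange that $a'=b\,\pi(S^*)$ lies in $a\gamma_{k+2}$. Finally, let $w^b$ pass under $S^*$ and return over it.
\end{proof}

From now on, $T=300\,\ell^3$.

\begin{Theorem}\label{trans}
Let $t$ be generating and $T$-rich. Let $p$ be any heavy point of $t$, and let $x$ be any $G$-conjugate of its value. Then $t\sim xt'$ with $t'$ generating, by an equivalence that takes $p$ to the first point.
\end{Theorem}

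\begin{proof}
Emit two basis words. One of them does not contain $p$. Move $p$ to the front under the other letters. We get $t\sim wt_0$, where $w$ is the value of $p$. The word $t_0$ is generating, since it contains a basis word and generates $G$ modulo $N$. Emit a basis word $S$ from $t_0$ and move it over the remainder, so that $t\sim wt_1S$.

Let $L$ be a letter of $t_1$ and $z\in\gen(L)$. Move $w$ over the letters before $L$, apply \eqref{pass}, and move the point back to the front over everything. This replaces $w$ by $w^z$, does not change $t_1$ modulo $N$, and does not change $S$. The elements $z$ generate $G$ modulo $N$. By repeating this we get $t\sim wt_2$, where $t_2$ is generating and $x=w^a$ for some $a\in N$.

By Lemmas \ref{regen} and \ref{coset} we have $t_2\sim FWt_3$, where $F$ is $\ell$-spanning, the subproducts of $W$ contain a coset $k\gamma_\infty$, and $t_3$ is generating. Since $\gamma_{\ell+1}=\gamma_\infty$, Lemma \ref{nilp} lets us replace $w$ by $w^b$ with $b\in ak^{-1}\gamma_\infty$. Then $b^{-1}a$ is a subproduct of $W$. Move our point to the right end of $W$, under the letters of this subproduct and over all others. Then move it back over everything. Its value is now $w^a=x$, and $t_3$ has not changed.
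\end{proof}

\begin{Corollary}\label{emit}
Let $t$ be generating. Choose some heavy points of $t$ such that the remaining points form a $T$-rich word. Let $Y$ be obtained by listing the chosen points in any order and replacing their values by any $G$-conjugates. Then $t\sim Yt'\sim t''Y$ with $t'$ and $t''$ generating.
\end{Corollary}

\begin{proof}
Apply Theorem \ref{trans} repeatedly, and then use \eqref{swap}.
\end{proof}

\section{The lifting invariant}\label{invariant}

Let $c\subset N\setminus\{1\}$ be a union of $N$-classes that generates $N$. Put
$$U(c)\ =\ \langle\,[x],\ x\in c\ :\ [x][y]=[y][x^y]\,\rangle.$$
The map $\partial:U(c)\to N$, $[x]\mapsto x$, is onto. Since $v^{-1}[x]v=[x^{\partial v}]$, its kernel $J(c)$ is central. The abelianization of $U(c)$ is the free abelian group $\bZ^{c/N}$ on the $N$-classes in $c$. For a word $A=x_1\cdots x_n$ in $c$ put $u(A)=[x_1]\cdots[x_n]$.

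A commuting pair of elements of $N$ defines a class in $H_2(N)=H_2(N,\bZ)$. For any subset $c'$ of $N$, let $\Theta(c')$ be generated by the classes of the commuting pairs whose first entry lies in $c'$. We recall from \cite{EVW}, \cite{Wo} that the natural map $H_2(N)\to J(c)$ attached to the central extension induces an isomorphism
\begin{equation}\label{H2}
H_2(N,c)\ :=\ H_2(N)/\Theta(c)\ \cong\ J(c)\cap[U(c),U(c)].
\end{equation}
Here is the reason. The five-term exact sequence identifies the image. The group $\Theta(c)$ is killed because $[x]$ commutes with all lifts of the centralizer of $x$. Conversely, $c$ lifts equivariantly to a Schur cover of $N$ modulo $\Theta(c)$. So $U(c)$ maps to that group, and by naturality the kernel is no larger.

Now let $c$ be a union of $G$-classes, and write $U=U(c)$, $J=J(c)$. Then $G$ acts on $U$ by $[x]^a=[x^a]$. A {\bf core} is a word without heavy points that generates $G$ modulo $N$. A {\bf pair} $(u,E)$ consists of an element $u\in U$ and a core $E$. Its product is $\partial(u)\pi(E)$. Its type is the type of $E$ together with the image $\deg u$ of $u$ in $\bZ^{c/G}$. Let $\approx$ be the equivalence relation on pairs generated by
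\begin{equation}\label{approx}
(u[y],E)\ \approx\ (u[y'],E')\qquad\text{whenever } u\in U,\ \ y,y'\in c,\ \ yE\sim y'E'.
\end{equation}
It preserves product and type, and it is compatible with left multiplication by $U$. Its definition involves only words with a single heavy point.

Every generating word with heavy points in $c$ is equivalent to a word $AE$, with $A$ heavy and $E$ a core. By (F3),
\begin{equation}\label{welldef}
AE\sim A'E'\quad\Longrightarrow\quad(u(A),E)\approx(u(A'),E')
\end{equation}
for all words $A,A'$ in $c$ and all cores $E,E'$. We call the class of $(u(A),E)$ the {\bf invariant} of the word.

\begin{Theorem}\label{main}
Fix a type that is $17T$-rich; if $N=G$, then $5T$-rich suffices. Let $c$ be the union of its heavy classes. Then the invariant is a bijection from the equivalence classes of generating words of this type to the $\approx$-classes of pairs of this type. It preserves products.
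\end{Theorem}

The proof is completed in section \ref{cancel}. Let $\Omega$ be the word in which each $x\in c$ occurs $|G|$ times in succession.

\begin{Lemma}\label{stable}
The map in Theorem \ref{main} is surjective. If $t$ and $t'$ have the same invariant, then $\Omega^jt\sim\Omega^jt'$ for some $j$.
\end{Lemma}

\begin{proof}
In the monoid of equivalence classes of words in $c$, the element $\Omega$ is central and divisible by every generator. Inverting it therefore gives a group, and this group has the universal property of $U$. So every element of $U$ has the form $u(\Omega)^{-j}u(B)$. Further, $u(A)=u(A')$ if and only if $\Omega^jA\sim\Omega^jA'$ for some $j$. After multiplication by a power of $\Omega$, each step \eqref{approx} thus becomes an equivalence $ByE\sim By'E'$. This proves the second claim.

Given a pair $(u,E)$ of our type, write $u(\Omega)^ju=u(B)$. Increasing $j$, we may assume that $B$ contains $\Omega$, so that $BE$ is generating. By Corollary \ref{emit}, $BE\sim\Omega^jAE'$ with $AE'$ generating. Apply \eqref{welldef} and multiply by $u(\Omega)^{-j}$. This gives $(u,E)\approx(u(A),E')$.
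\end{proof}

Next we show that only finitely many values of $u$ matter. Put $\bar U=U/[J,G]$, and let $J_0$ be the kernel of $\deg:J/[J,G]\to\bZ^{c/G}$.

\begin{Lemma}\label{finite}
The $\approx$-class of $(u,E)$ depends only on $E$ and on the image of $u$ in $\bar U$. Moreover $|J_0|\le2^{2\ell^2}$.
\end{Lemma}

\begin{proof}
Let $Y$ be a word in $c$ of product $1$. Formula \eqref{pass} remains valid with a word of points in place of $y$, where the entries of $L$ get multiplied by its product or the inverse. So $YL\sim LY^z$ for $z\in\gen(L)$. Since $Y$ and $Y^z$ commute with all words, $YE\sim Y^aE$ for all $a\in\langle E\rangle$. By \eqref{welldef}, the group
$$\{j\in J:\ (uj,E)\approx(u,E)\ \text{ for all } u\in U\}$$
contains $u(Y)^{-1}u(Y)^a$. The elements $u(Y)$ generate $J$, the group $N$ acts trivially on $J$, and $G=N\langle E\rangle$. So the displayed group contains $[J,G]$.

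Let $\Lambda$ be the kernel of $\bZ^{c/N}\to N^{\rm ab}$. By \eqref{H2}, the $G$-module $J$ is an extension of $\Lambda$ by $H_2(N,c)$. Take coinvariants. The kernel of $J_G\to\Lambda_G$ has order at most $|H_2(N)|$. This is at most $2^{\ell^2}$, by Green's bound \cite{Gr} applied to the Sylow subgroups. The kernel of $\Lambda_G\to\bZ^{c/G}$ is a quotient of $H_1(G,N^{\rm ab})$. Since $G$ has $\ell$ generators, the latter group is a subquotient of $(N^{\rm ab})^\ell$, so its order is at most $2^{\ell^2}$.
\end{proof}

\section{Cancelling a branch point}\label{cancel}

It remains to cancel $\Omega^j$ in Lemma \ref{stable}. The difficulty is that the class of the point to be cancelled may occur only once in the rest of the word.

This section is to be read twice. In the first reading $N=G$, we put $k=T$, and we obtain Theorem \ref{main} for $N=G$. In the second reading $N$ is arbitrary, we put $k=5T$, and Theorem \ref{main} may be used for the pair $(N,N)$. A {\bf reservoir} is a heavy word that generates $N$ and is $k$-rich for $(N,N)$. Every $G$-conjugate of a reservoir is a reservoir.

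Suppose that $xA\sim xA'$, where $x$ is heavy and $A'$ is generating and $T$-rich. Then the equivalence can be chosen to match the first points. Indeed, suppose it takes the first point to a point $p$ of $A'$. By Theorem \ref{trans}, $A'\sim xA''$ with $p$ in front. Interchange the two equal points of $xxA''$ by a braid move, and then transform $xA''$ back into $A'$. We call the first point the {\bf marked point}. By (F2), a push of the marked point takes $xA$ to a word $xA_1$ with $A_1\sim A'$.

\begin{Lemma}\label{protected}
Let $x$ be heavy and $xA\sim xA'$, where $A$ and $A'$ are generating and $T$-rich. Assume that $A$ has a point in the class $x^G$. Then $AZ_0Z_1Z_2\sim A'Z_0Z_1Z_2$ for all reservoirs $Z_0,Z_1,Z_2$.
\end{Lemma}

\begin{proof}
Since $\pi(A)=\pi(A')$, by \eqref{swap} it suffices to prove, for all reservoirs, that
\begin{equation}\label{goal}
(Z_0Z_1)^xAZ_2\ \sim\ (Z_0Z_1)^xA'Z_2.
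\end{equation}

A state is a triple $(y,w,B)$, where $y\in x^N$, $w\in x^G$, and the word $B$ generates $G$ modulo $N$. Put $D=BZ_2$. Theorem \ref{trans}, for $(N,N)$ and for $(G,N)$, gives words $Z'$ and $D'$ with
$$Z_1y\sim xZ',\qquad wD\sim xD'.$$
Now $Z'x\sim(xZ')^x\sim(Z_1y)^x$. Therefore
\begin{equation}\label{tau}
Z_0^x\,Z'\,wD\ \sim\ Z_0^x\,Z'\,xD'\ \sim\ (Z_0Z_1y)^x\,D'.
\end{equation}
The left side does not involve $D'$, and the right side does not involve $Z'$. So their common class $\tau(y,w,B)$ depends on neither choice. The left side shows that $\tau$ is unchanged by a push of $w$ within the word $wB$.

We claim that $\tau$ is also unchanged by the push of $w$ around $y$, that is, by two braid moves $yw\sim y'w'$. Here $y'=y^w$ and $w'=w^{y'}$.

\smallskip\noindent{\bf Case 1: First reading.}
Here $(w,y^w,B)$ is also a state, and we show that a single braid move preserves $\tau$. Put $\tilde y=y^{\pi(Z_1)^{-1}}$ and $P=Z_1wD$. By the right side of \eqref{tau}, the class $\tau(y,w,B)$ contains
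$$(Z_0\tilde y)^x\,P_1,\qquad\text{where } P_1=Z_1^xD' \text{ satisfies } xP_1\sim P.$$
Choose $Z''$ with $Z_1w\sim xZ''$. By the left side of \eqref{tau}, the class $\tau(w,y^w,B)$ contains $Z_0^xZ''y^wD$. Pass $y^w$ to the left under $Z''$. Since $\pi(Z'')=x^{-1}\pi(Z_1)w$, its value becomes $\tilde y^x$. So this class contains
$$(Z_0\tilde y)^x\,P_2,\qquad\text{where } P_2=Z''D \text{ satisfies } xP_2\sim P.$$
By Corollary \ref{emit}, $(Z_0\tilde y)^x\sim Vx$ for some $V$. Hence both classes contain $VP$.

\smallskip\noindent{\bf Case 2: Second reading.}
By Corollary \ref{emit} for $(N,N)$, there are words $Z',Z'',Z'''$, each generating $N$, with
$$Z_1y\sim xZ',\qquad Z_1y'\sim xZ'',\qquad Z''w'\sim Z'''w.$$
They have the same $N$-classes as $Z_1$, with the same multiplicities. Let $c_0$ be the union of these classes. We have $xZ'w\sim xZ'''w$, so $Z'$ and $Z'''$ have the same product. By \eqref{H2}, the elements $u(Z')$ and $u(Z''')$ of $U(c_0)$ differ by the image of an element of $H_2(N)$. They become equal in $U(c_0\cup x^N\cup w^N)$. Using \eqref{H2} again, we get
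$$u(Z''')=u(Z')\,\theta_1\theta_2\quad\text{in } U(c_0),$$
where $\theta_1$ comes from $\Theta(x^N)$ and $\theta_2$ comes from $\Theta(w^N)$.

Now apply Theorem \ref{main} for $(N,N)$, with empty core. In that situation $\approx$ is equality. By surjectivity there is a word $Z^*$ in $c_0$ that generates $N$ and has $u(Z^*)=u(Z')\theta_1$. By injectivity, $xZ^*\sim xZ'$ and $Z^*w\sim Z'''w$. So $Z^*$ is an allowed choice in \eqref{tau} for the state $(y,w,B)$, and
$$Z_0^x\,Z^*wD\ \sim\ Z_0^x\,Z''w'D.$$
This proves the claim.

\smallskip
By Theorem \ref{trans} we may assume $A=xB$. View a state $(y,w,B)$ as the word $ywB\sim w\,y^wB$, with $w$ as marked point. The two kinds of pushes considered above generate all pushes of the marked point, and they keep $y$ in $x^N$. So they lead from $(x,x,B)$ to a state $(y_1,x,B_1)$ with $y_1^xB_1\sim A'$. When $w=x$ we may take $D'=D$ in \eqref{tau}. The values of $\tau$ at these two states are then the two sides of \eqref{goal}.
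\end{proof}

\begin{Proposition}\label{cancelpoint}
Let $x$ be heavy and $xA\sim xA'$, where $A$ and $A'$ are generating and $(3k+2T)$-rich. Assume that $A$ has a point in the class $x^G$. Then $A\sim A'$.
\end{Proposition}

\begin{proof}
By Corollary \ref{emit} we may assume that $A=BY$ with $Y=Y_0Y_1Y_2$, where
\begin{itemize}
\item each $Y_i$ is a concatenation of $k+2\ell+2$ basis words;
\item $B$ is $(T+1)$-rich and has a point in the class $x^G$.
\end{itemize}
This is possible since $3(k+2\ell+2)+T+2\le3k+2T$.

There is a sequence of local moves, each involving the marked point, from $xA$ to a word $xA_1$ with $A_1\sim A'$. During these moves the unmarked letters keep their order. Thus the points of $Y$ stay to the right of all handles and light points, and they are only replaced by $N$-conjugates.

Let $t$ be a word in this sequence. Call a set $Q$ of points of $Y$ good for $t$ if $|Y\setminus Q|\le2\ell+2$ and $t\setminus Q$ is generating. For such $Q$, Theorem \ref{trans} gives $t\setminus Q\sim xP$ with $P$ generating. Let $\sigma(t)$ be the class of $P\tilde Q$.

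\smallskip\noindent{\bf Independence of $P$.}
Let $P'$ be another choice. The words $P$ and $P'$ have the same type. They are $(T+1)$-rich and have a point in $x^G$. By Corollary \ref{emit} there is a basis word $S$ such that both are equivalent to words ending in $S$.

Write $\tilde Q=\tilde Q_0\tilde Q_1\tilde Q_2$ according to the decomposition of $Y$. The letters of $\tilde Q_i$ are $N$-conjugates of all but at most $2\ell+2$ letters of $Y_i$. So $\tilde Q_i$ is $k$-rich for $(N,N)$. Corollary \ref{emit} for $(N,N)$ gives $S\tilde Q_i\sim Z_iS$ with a reservoir $Z_i$. Hence $S\tilde Q\sim SZ$, where $Z=(Z_0Z_1Z_2)^{\pi(S)}$. By Lemma \ref{protected},
$$P\tilde Q\ \sim\ PZ\ \sim\ P'Z\ \sim\ P'\tilde Q.$$

\smallskip\noindent{\bf Independence of $Q$.}
By Lemma \ref{subword}(a), two nested good sets give the same class. So all good sets with $|Y\setminus Q|\le\ell+1$ give the same class, as we see by intersecting two of them. We use these sets to define $\sigma(t)$.

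\smallskip\noindent{\bf Invariance.}
Some set of at most $\ell$ letters of $t$ generates $G$. So there is a good set with $|Y\setminus Q|\le\ell+1$ that avoids the letters of the next move. By Lemma \ref{subword}(b), this move does not change $\sigma$.

Finally, for $t=xA$ choose $Q$ such that $A\setminus Q$ is generating, and take $P=A\setminus Q$. This shows that $\sigma(xA)$ is the class of $A$. Likewise $\sigma(xA_1)$ is the class of $A_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $3k+2T=5T$ in the first reading and $3k+2T=17T$ in the second. By Lemma \ref{stable}, it remains to deduce $t\sim t'$ from $\Omega^jt\sim\Omega^jt'$. Every letter of $\Omega$ is conjugate to a point of $t$. So Proposition \ref{cancelpoint} cancels the letters of $\Omega^j$ one at a time.
\end{proof}

\section{Cancelling a handle}

Let $e=(1,1)$ be the trivial handle, and put $h_0=101\ell^2$.

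\begin{Lemma}\label{trivialhandle}
Every word with at least $h_0$ handles is equivalent to a word $et'$.
\end{Lemma}

\begin{proof}
We may assume that the word has no points. Let $I(t)$ be the set of all $b$ such that $t\sim(a,b)t'$ for some $a$ and $t'$. Then $I(t')\subset I(t)$ whenever $t\sim Wt'$. By \eqref{swap} and \eqref{slide}, $I(t)$ contains every non-empty subproduct of the second entries of the handles of $t$.

We first show that $1\in I(t)$ if $t$ has at least $100\ell^2$ handles. Suppose not. Start with $K=\{1\}$. As long as possible, split off a handle $(a,b)$ with $|Kb\setminus K|>|K|/10$, and replace $K$ by $K\cup Kb$. This uses at most $10\ell$ handles. It ends with a set $K_1$ and a remainder $t_1$. Carry out $8\ell+1$ such rounds. They use at most $90\ell^2$ handles, and they give sets $K_i$ of size $k_i\ge2$ and remainders $t_i$.

The set
$$D_i=\{b\in G:\ |K_ib\cap K_i|\ge\tfrac9{10}k_i\}$$
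is closed under inversion. It has at most $\frac{10}9k_i$ elements, because $\sum_b|K_ib\cap K_i|=k_i^2$. By the stopping rule it contains $I(t_i)$, so it contains $K_{i+1}$ and $K_{i+2}^{-1}$. These two sets meet only in $1$, since otherwise a non-empty subproduct would be trivial. Thus
$$k_{i+1}+k_{i+2}\ \le\ \tfrac{10}9k_i+1\ \le\ 1.62\,k_i,$$
and one of $k_{i+1},k_{i+2}$ is at most $0.81\,k_i$. After $4\ell$ such steps we reach a set of size at most $2^\ell\,0.81^{4\ell}<1$, a contradiction.

So we can split off handles $(a_0,1),\dots,(a_\ell,1)$. They commute with each other, and $(a,1)(a',1)\sim(a'^{-1}a,1)(a',1)$ by \eqref{slide}. One of the $a_i$ lies in the subgroup generated by the others, so it can be changed to $1$.
\end{proof}

\begin{Proposition}\label{cancelhandle}
For $h\ge310\ell^2$, the map $A\mapsto eA$ is a bijection from the classes of words with $h$ handles to the classes of words with $h+1$ handles.
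\end{Proposition}

\begin{proof}
Lemma \ref{trivialhandle} gives surjectivity. Let $t$ have $h+1\ge3h_0+4$ handles. Choose a set $Q$ of letters such that $t\setminus Q$ has between $h_0$ and $2h_0+4$ handles. Write $t\setminus Q\sim eP$ and $\tilde Q\sim eQ'$. Then $P\tilde Q\sim(t\setminus Q)Q'$, so the class of $P\tilde Q$ does not depend on $P$.

By Lemma \ref{subword}(a), nested sets $Q$ give the same class. Hence all $Q$ that leave at most $h_0+2$ handles in $t\setminus Q$ give the same class $\sigma(t)$. By Lemma \ref{subword}(b) and (F1), $\sigma(t)$ depends only on the class of $t$. For $t=eA$, choosing $Q$ inside $A$ shows that $\sigma(t)$ is the class of $A$.
\end{proof}

\part{Classification of components}

\section{The components of a Hurwitz space}

Say that $\C$ is {\bf deep in} the normal subgroup $N$ if, for every normal subgroup $M$ of $G$ with $M\subsetneq N$, at least $5100\,\ell^4$ of the $C_i$ lie in $N\setminus M$. Classes are counted with multiplicity.

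\begin{Lemma}\label{deep}
(a) If $\C$ is deep in $N\ne1$, then its type is $17T$-rich for $(G,N)$.

(b) Every $\C$ is deep in some normal subgroup $N$ that contains all but at most $5100\,\ell^5$ of the $C_i$.
\end{Lemma}

\begin{proof}
(a) We build $17T$ basis words one letter at a time. At each moment fewer than $17T\ell=5100\,\ell^4$ points have been used. Suppose the current word generates $H\ne N$. Then some unused $C_i\subset N$ is not contained in $\bigcap_{a\in G}H^a$, so it has an element outside $H$. Append this element.

(b) Start with $N=G$. Whenever some $M$ violates the condition, replace $N$ by $M$. This happens at most $\ell$ times.
\end{proof}

First let $N=G$, and let $c$ be the union of the $C_i$. The {\bf lifting invariant} of a generating system is
$$\lambda\ =\ \prod_j\,[\hat a_j,\hat b_j]\ \prod_i\,[x_i]\ \in\ J(c),$$
where $\hat a_j,\hat b_j$ are arbitrary lifts to $U(c)$. It is the value on the boundary loop of a lift of the monodromy to $U(c)$ that sends each loop around a puncture to a generator $[x]$. Hence it is constant on equivalence classes.

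\begin{Theorem}\label{thmA}
Suppose that for each proper normal subgroup of $G$, at least $5100\,\ell^4$ of the $C_i$ lie outside it. Let $g_0\ge0$ be arbitrary. Then two generating systems with orbit genus $g_0$ and classes $\C$ are equivalent if and only if they have the same lifting invariant. Such systems exist if and only if $C_1\cdots C_r\subset[G,G]$. In that case $\Hs(g,G,\C)$ has exactly $|H_2(G,c)|$ components.
\end{Theorem}

\begin{proof}
Theorem \ref{main} applies with $N=G$, and cores consist of handles. Extend $\lambda$ to pairs by $\lambda(u,E)=u\prod[\hat a_j,\hat b_j]$. This is constant on $\approx$-classes.

Let $L$ be a letter of $E$ and let $y\in c$. A suitable conjugate of $y$, placed in front of $E$, arrives at $L$ with value $y$ after passing under the preceding letters. Apply \eqref{push}, and return the point to the front under everything. Thus a step \eqref{approx} can replace a handle $(a,b)$ by $(ay^{-1},b)$ or by $(ay^{-1},yb)$, leaving the other letters of $E$ unchanged. Since $c$ generates $G$, every pair is equivalent to one whose handles are all trivial. For such a pair $\lambda=u$.

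So $\lambda$ identifies the set of components with the set of elements of $J(c)$ whose degree is the vector of multiplicities of $\C$. This set is non-empty exactly when that vector maps to $1$ in $G^{\rm ab}$. By \eqref{H2} it is then a coset of $H_2(G,c)$.
\end{proof}

Now let $N$ be any normal subgroup. Call two cores {\bf congruent} if they have the same pattern of points and handles, corresponding handles agree modulo $N$, and corresponding points are $N$-conjugate. Homeomorphisms preserve congruence. We say that $E$ and $E'$ have the same {\bf quotient class} if $E$ is equivalent to a core congruent to $E'$. For a $G$-curve $X$, the quotient class records the topological type of the $G/N$-curve $X/N$, together with an $N$-class of lifts for each of its inertia generators.

\begin{Theorem}\label{thmB}
Let $(g,G,\C)$ be any ramification type. Choose $N$ as in Lemma \ref{deep}(b), and let $c$ be the union of the $C_i$ that lie in $N$. Let $\mathcal P$ be the set of all $(\bar u,E)$ such that
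\begin{itemize}
\item $E$ is a core with $\min(g_0,310\ell^2)$ handles and with one point from each $C_i\not\subset N$; there are at most $5100\,\ell^5$ such points;
\item $\bar u\in\bar U$, its degree is the vector of multiplicities of the $C_i\subset N$, and $\partial(\bar u)\pi(E)=1$.
\end{itemize}
Then the following hold.
\begin{enumerate}
\item[(a)] The components of $\Hs(g,G,\C)$ correspond bijectively to the classes of $\mathcal P$ under the relation \eqref{approx}.
\item[(b)] The abelian group $J_0$, of order at most $2^{2\ell^2}$, acts on the set of components. Two components lie in the same orbit if and only if their cores have the same quotient class.
\end{enumerate}
If $N=1$, then $\bar U$ is the trivial group and \eqref{approx} is to be read as $E\sim E'$.
\end{Theorem}

\begin{proof}
By Proposition \ref{cancelhandle} we may remove trivial handles until $\min(g_0,310\ell^2)$ handles remain. This settles the case $N=1$. For $N\ne1$, part (a) follows from Theorem \ref{main} and Lemmas \ref{finite} and \ref{deep}.

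The group $J_0$ acts by multiplication on $\bar u$. A push of a heavy point replaces a core by a congruent one. So by (F2) the quotient class is constant on $\approx$-classes, and hence on $J_0$-orbits.

Conversely, as in the proof of Theorem \ref{thmA}, steps \eqref{approx} can change a single handle arbitrarily within its class modulo $N$. By \eqref{swap} they can also replace a single light point $z$ by $yzy^{-1}$, for any $y\in c$. So if two elements of $\mathcal P$ have the same quotient class, we can make their cores equal. Their first entries then have the same degree and the same image under $\partial$. Thus they differ by an element of $J_0$.
\end{proof}

\section{Counting components and deciding equivalence}

An action is given by the multiplication table of the group and a generating system. Two actions on curves of genus $g$ are {\bf topologically equivalent} if their generating systems become equivalent under some isomorphism of the groups. This means that they define conjugate subgroups of the mapping class group of genus $g$.

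\begin{Theorem}\label{thmC}
(a) For every ramification type, the spaces $\Hs(g,G,\C)$ and $\M(g,G,\C)$ have at most $2^{O(\ell^6)}$ components.

(b) There is a deterministic algorithm that counts the components of $\Hs(g,G,\C)$, and decides whether two generating systems belong to the same component, in time $(g_0+r)^{O(1)}\,2^{O(\ell^6)}$.

(c) Topological equivalence of finite group actions in genus $g\ge2$ can be decided in time $\exp(O(\log^6g))$.
\end{Theorem}

\begin{proof}
(a) The cores in Theorem \ref{thmB} have $O(\ell^5)$ letters, so there are at most $2^{O(\ell^6)}$ of them. Each occurs in at most $|J_0|$ elements of $\mathcal P$. Thus $|\mathcal P|\le2^{O(\ell^6)}$. Every component of $\M(g,G,\C)$ is the image of a component of $\Hs(g,G,\C)$.

(b) The local moves are generated by a fixed finite list of substitutions, because mapping class groups are finitely generated. So the class of a word with $n$ letters can be listed in time $2^{O(n\ell)}$.

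As long as there are more than $310\ell^2$ handles, search the class of $h_0$ of them for a trivial handle and delete it. This is justified by Lemma \ref{trivialhandle} and Proposition \ref{cancelhandle}. Next find $N$ by the procedure in Lemma \ref{deep}(b). There are at most $2^{\ell^2}$ subgroups to inspect. If $N=1$, the words now have $O(\ell^5)$ letters and we list their classes directly.

Let $N\ne1$. The group $U$ has a presentation of size $|G|^{O(1)}$, and $J$ is a central subgroup of index $|N|$. The Reidemeister--Schreier process gives a presentation of $J$ and the action of $G$ on its generators. The Smith normal form, which can be computed in polynomial time \cite{KB}, then gives coordinates on $J/[J,G]$. So we can calculate in $\bar U$ in polynomial time, and we can list $\mathcal P$.

For each element $(\bar u,E)$ of $\mathcal P$ and each $y\in c$, list the class of the word $yE$. This yields all edges \eqref{approx} of a graph on $\mathcal P$. By Theorem \ref{thmB}, its connected components are the components of $\Hs(g,G,\C)$. To locate a given system, move its heavy points to the front and multiply their generators in $\bar U$.

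(c) We have $|G|\le84(g-1)$, $g_0\le g$ and $r\le2g+2$. There are at most $2^{\ell^2}$ isomorphisms between the two groups, and they can be listed by trying all images of a generating set. Apply (b) to each of them.
\end{proof}

By \ref{orbits}, the same algorithm counts the components of $\M(g,G,\C)$ whenever this locus has dimension greater than $3$.

\begin{Remark}\label{sharp}
The following examples limit the possible improvements.

(i) Let $G=(\bZ/3)^d\rtimes\{\pm1\}$ and $g_0=0$. Let $\C$ consist of $r$ copies of the class of involutions, with $r$ even and $6\le r\le d$. All $C_i$ lie outside every proper normal subgroup, and their product lies in $[G,G]$. But $r$ involutions do not generate $G$. So the threshold in Theorem \ref{thmA} has to be at least linear in $\ell$.

(ii) Let $G=(\bZ/2)^\ell$ act freely, with $g_0$ large. By \cite{DT} the Hurwitz space has $|H_2(G)|=2^{\ell(\ell-1)/2}$ components. So its number of components is not bounded by a polynomial in $|G|$.

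(iii) For a group $G$ of order $n\ge2$, take the word with one handle $(a,1)$ for each $a\in G$. Its class does not depend on the order of the handles. It defines a free action in genus $n(n-1)+1$. Two such actions are topologically equivalent if and only if the groups are isomorphic. So a polynomial time algorithm in Theorem \ref{thmC}(c) would give one for the isomorphism problem of groups given by multiplication tables.
\end{Remark}

\end{document}
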